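\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,latexsym}


\title{An iterated logarithm bound for locally plane graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\maketitle

\begin{abstract}
A graph drawn in the plane is {\em $k$-locally plane} if none of its paths of length at most $k$
crosses itself. Tardos constructed $k$-locally plane straight-line drawings with $n$ vertices and
$\Omega(n\log^{(\lfloor k/2\rfloor)}n)$ edges, where $\log^{(j)}$ is the $j$ times iterated logarithm.
The upper bounds have been much larger: $O(n\log^2n)$ when $k\ge4$ and any two edges meet at most once,
and $O(n^{3/2})$ for arbitrary drawings. We show that iterated logarithms give the right type of growth,
however often the edges cross. If $k\ge 2^{j+1}+2$, then every $k$-locally plane drawing has
$O(3^jn\log^{(j)}n)$ edges. In particular, the number of edges is $O(n\log n)$ for $k=6$ and
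$O(n\log\log n)$ for $k=10$.
\end{abstract}

\section{Introduction}

A {\em topological graph} is a graph without loops or multiple edges whose vertices are distinct points
in the plane and whose edges are Jordan arcs. Each arc joins its two endpoints and contains no other
vertex, and any two arcs have finitely many points in common. Two edges {\em cross} if they share an
interior point. They may do so many times, even if they are adjacent. A topological graph is {\em simple}
if any two of its edges have at most one common point, and it is {\em geometric} if its edges are
straight-line segments. The {\em length} of a path or a walk is the number of its edges. We write
$\log x=\max(1,\log_2x)$, $\log^{(0)}x=x$, and $\log^{(j+1)}x=\log(\log^{(j)}x)$.

By Euler's formula, a drawing without crossings has fewer than $3n$ edges. How much of this bound
survives if crossings are forbidden only between edges that are close to each other in the graph?

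\medskip

\noindent {\bf Definition.}
A topological graph is {\em $k$-locally plane} if no two edges of a path of length at most $k$ cross.

\medskip

The question was raised by Pach, Pinchasi, Tardos, and T\'oth~\cite{PPTT04}. They proved that the maximum
number of edges of a $3$-locally plane geometric graph on $n$ vertices is $\Theta(n\log n)$, and they
lowered the upper bound to $O(n\log n/\log\log n)$ for $k\ge5$. Tardos showed that no value of $k$ forces
a linear bound.

\medskip

\noindent {\bf Theorem A.} \cite{T13}
{\em For every fixed $k\ge3$, there are $k$-locally plane geometric graphs with $n$ vertices and
$\Omega(n\log^{(\lfloor k/2\rfloor)}n)$ edges.}

\medskip

Less is known when the edges may be curved. Every $3$-locally plane topological graph has $O(n^{3/2})$
edges~\cite{PPTT04}. Recently, Keszegh, Suk, Tardos, and Zeng~\cite[Theorem 1.8]{KSTZ25} proved the bound
$O(n\log^2n)$ for $4$-locally plane {\em simple} topological graphs. We know of no published near-linear
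bound for arbitrary topological graphs, for any $k$. Even for geometric graphs, the published upper bounds
that we know exceed $n$ by at least a power of $\log n$.

This leaves open whether the iterated logarithms in Theorem A reflect the truth or only the method of
construction. Our main result says that they reflect the truth, and that this requires no assumption on
the shape of the edges.

\medskip

\noindent {\bf Theorem 1.}
{\em Let $j\ge1$ and $k\ge2^{j+1}+2$. Every $k$-locally plane topological graph with $n$ vertices has at
most
$$10\cdot3^{j-1}\,n\,(\log^{(j)}n+4)$$
edges.}

\medskip

Let ${\rm ex}_k(n)$ be the maximum number of edges of a $k$-locally plane topological graph on $n$
vertices. By Theorems A and 1, for every fixed $k\ge6$ we have
\begin{equation}\label{both}
\Omega\bigl(n\log^{(\lfloor k/2\rfloor)}n\bigr)\;\le\;{\rm ex}_k(n)\;\le\;
O\bigl(n\log^{(\lfloor\log_2(k-2)\rfloor-1)}n\bigr).
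\end{equation}
The same inequalities hold if we consider only simple, or only geometric, drawings.

\smallskip

A standard way to bound the number of edges of a topological graph is to halve it repeatedly, using the
relation between crossings and bisection width~\cite{PSS96}. This takes about $\log n$ rounds, and it is
not clear how such an argument could bound the average degree by $\log\log n$. We will instead move a line
across the drawing and look, at each moment, only at the edges that are about to be reached.

We call a graph {\em $M$-sparse} if, for every $h$, each of its subgraphs with $h$ vertices has at most
$Mh$ edges. A topological graph is {\em polygonal} if its edges are polygonal arcs and no three of them
share an interior point, no two of them overlap, and no bend of one edge lies on another.

\medskip

\noindent {\bf Definition.}
Let $G$ be a polygonal topological graph, and let $\lambda$ be a vertical line that passes through no
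vertex, bend, or crossing point. An edge is {\em free} if it lies entirely to the left of $\lambda$. The
{\em depth} of a vertex $v$ to the left of $\lambda$ is the smallest length of a walk that starts at $v$
and contains an edge meeting $\lambda$. If there is no such walk, the depth is infinite.

\medskip

The next statement is the only place where the topology of the plane is used. Its constant does not
depend on the depth.

\medskip

\noindent {\bf Theorem 2.}
{\em Let $G$ and $\lambda$ be as above, let $r\ge1$, and suppose that $G$ is $(2r+4)$-locally plane. Then
the free edges that have an endpoint of depth at most $r$ form a $9$-sparse graph.}

\medskip

The rest of the argument concerns abstract graphs whose vertices are labelled by integers. All intervals
below are intervals of integers.

\medskip

\noindent {\bf Definition.}
Let $f:V(G)\to\{0,1,\ldots,d-1\}$. For $i\ge0$, let $f_i(v)$ be the largest value of $f$ on the vertices
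at distance at most $i$ from $v$ in $G$. The {\em $s$-span} of an edge $uv$ is the interval
$$\bigl[\,\min(f(u),f(v)),\ \max(f_s(u),f_s(v))\,\bigr].$$
The labelling $f$ is {\em $(s,M)$-thin} if, for every integer $t$, the edges whose $s$-span contains $t$
form an $M$-sparse graph.

\medskip

\noindent {\bf Theorem 3.}
{\em Let $j\ge1$. If a graph with $n$ vertices has a $(2^j-2,M)$-thin labelling with values in
$\{0,1,\ldots,d-1\}$, then it has at most $3^{j-1}Mn(\log^{(j)}d+4)$ edges.}

\medskip

The proof of Theorem 1 runs as follows. We label each vertex according to how far to the right its edges
reach. Theorem 2 shows that this labelling is thin, with $s$ about $k/2$. From any thin labelling with $d$
values we construct another one with only about $\log d$ values, at the price of halving $s$ and tripling
$M$. When $s$ has dropped to $0$, a direct count gives one more logarithm.

The reduction from $d$ to $\log d$ replaces two numbers by the position of the first binary digit in which
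they differ. This device is familiar from the stepping-up lemma of Ramsey theory~\cite{EHR65} and from the
deterministic coin tossing of Cole and Vishkin~\cite{CV86}. It also appears in the thinning procedure
behind Theorem A. The last step in the proof of Theorem 2 is a well-known way of counting edges in convex
geometric graphs; see~\cite{BKV03} for this subject.

\medskip

\noindent {\bf Remarks.}
{\bf 1.} We do not determine the exact number of iterations of the logarithm. By (\ref{both}), it tends to
infinity with $k$ and lies between $\log_2k-O(1)$ and $k/2$. Theorem 1 also says nothing about $k\le5$, so
it improves the bound of~\cite{KSTZ25} only for $k\ge6$.

{\bf 2.} In Theorem 1, $j$ may depend on $n$. Let $\log^*n$ be the smallest $j\ge1$ with $\log^{(j)}n=1$.
Then every topological graph with more than $17\cdot3^{\log^*n}n$ edges contains a self-crossing path of
length at most $2^{\log^*n+1}+2$.

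{\bf 3.} Subgraphs of $k$-locally plane graphs are $k$-locally plane. Hence, for $k\ge2^{j+1}+2$, such a
graph has degeneracy, and therefore chromatic number, $O(3^j\log^{(j)}n)$.

\smallskip

Theorem 3 is proved in Section 2. Section 3 combines it with Theorem 2 to obtain Theorem 1, and Section 4
contains the proof of Theorem 2.

\section{The number of edges in graphs with a thin labelling\\
---Proof of Theorem 3}

We use two obvious facts. The union of an $M$-sparse and an $M'$-sparse graph is $(M+M')$-sparse, and a
vertex-disjoint union of $M$-sparse graphs is $M$-sparse.

A {\em dyadic interval of rank $q$} is an interval of the form $[a2^q,(a+1)2^q-1]$, where $a$ and $q$ are
nonnegative integers. Its {\em centre} is the largest element of its lower half if $q\ge1$, and its only
element if $q=0$. For nonnegative integers $x$ and $y$, let $\langle x,y\rangle$ be the smallest rank of a
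dyadic interval that contains both. If $x,y<d$, then $\langle x,y\rangle\le\lceil\log_2d\rceil$. Clearly,
\begin{equation}\label{mono}
\langle x',y'\rangle\le\langle x,y\rangle\qquad\mbox{whenever }\ x\le x'\le y'\le y.
\end{equation}

\medskip

\noindent {\bf Lemma 2.1.}
{\em Let $I$ be a dyadic interval of rank $q$, and let $0\le x\le y$. Suppose that $[x,y]$ meets $I$ and
$\langle x,y\rangle\ge q$. If $[x,y]\subseteq I$, then $[x,y]$ contains the centre of $I$. Otherwise, it
contains $\min I$ or $\max I$.}

\smallskip

\noindent {\bf Proof.}
The second statement is clear, and so is the first if $q=0$. If $q\ge1$ and $[x,y]\subseteq I$, then $x$
and $y$ cannot lie in the same half of $I$, because the halves have rank $q-1$. So $x$ is in the lower
half and $y$ is in the upper half. $\Box$

\medskip

\noindent {\bf Lemma 2.2.}
{\em If a graph with $n$ vertices has a $(0,M)$-thin labelling $f$ with values in $\{0,\ldots,d-1\}$, then
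it has at most $Mn(\lceil\log_2d\rceil+1)$ edges.}

\smallskip

\noindent {\bf Proof.}
Fix $q$ with $0\le q\le\lceil\log_2d\rceil$, and consider the edges $uv$ with
$\langle f(u),f(v)\rangle=q$. For each of them, $f(u)$ and $f(v)$ lie in the same dyadic interval $I$ of
rank $q$. By Lemma 2.1, the $0$-span of $uv$ contains the centre of $I$. So the edges that belong to a
given $I$ form an $M$-sparse graph. The graphs belonging to different intervals $I$ are vertex-disjoint.
Therefore, there are at most $Mn$ edges for each $q$. $\Box$

\medskip

\noindent {\bf Lemma 2.3.}
{\em Let $s\ge0$. If a graph has a $(2s+2,M)$-thin labelling $f$ with values in $\{0,\ldots,d-1\}$, then it
has an $(s,3M)$-thin labelling $g$ with values in $\{0,\ldots,\lceil\log_2d\rceil\}$.}

\smallskip

\noindent {\bf Proof.}
If the distance between two vertices $z$ and $w$ is at most $b$, then
\begin{equation}\label{ball}
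f_i(w)\le f_{i+b}(z)\qquad\mbox{for every }i\ge0.
\end{equation}
Define
$$g(v)=\langle f_s(v),f_{s+2}(v)\rangle.$$
Fix an integer $q\ge0$. Let $E_q$ be the set of edges whose $s$-span with respect to $g$ contains $q$. We
have to show that $E_q$ forms a $3M$-sparse graph. For each vertex $v$, let $I(v)$ be the dyadic interval
of rank $q$ that contains $f_{s+1}(v)$.

\smallskip

\noindent {\em Property A:} If $uv\in E_q$, then $I(u)=I(v)$.

The lower end of the span is at most $q$, so we may assume that $g(u)\le q$. Then the whole interval
$[f_s(u),f_{s+2}(u)]$ lies in one dyadic interval of rank $q$. By (\ref{ball}), it contains both
$f_{s+1}(u)$ and $f_{s+1}(v)$.

\smallskip

\noindent {\em Property B:} If $uv\in E_q$ and $I=I(u)=I(v)$, then the $(2s+2)$-span of $uv$ with respect
to $f$ contains $\min I$, $\max I$, or the centre of $I$.

The upper end of the $s$-span with respect to $g$ is at least $q$. So there is a vertex $w$ with
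$g(w)\ge q$ at distance at most $s$ from an endpoint $z\in\{u,v\}$. By (\ref{ball}),
$$f(z)\le f_s(w)\le f_{s+2}(w)\le f_{2s+2}(z),$$
and then (\ref{mono}) gives $\langle f(z),f_{2s+2}(z)\rangle\ge g(w)\ge q$. The interval
$[f(z),f_{2s+2}(z)]$ meets $I$, since both contain $f_{s+1}(z)$. By Lemma 2.1, it contains one of the three
points. This interval is part of the $(2s+2)$-span of $uv$ with respect to $f$, which proves Property B.

\smallskip

By Property A, the graph formed by $E_q$ is a vertex-disjoint union of graphs, one for each dyadic interval
of rank $q$. By Property B and the thinness of $f$, each of these is the union of at most three $M$-sparse
graphs. $\Box$

\medskip

\noindent {\bf Proof of Theorem 3.}
Put $d_0=d$ and $d_{i+1}=\lceil\log_2d_i\rceil+1$. Since $2^i-2=2(2^{i-1}-2)+2$, we can apply Lemma 2.3
$j-1$ times. The result is a $(0,3^{j-1}M)$-thin labelling with values in $\{0,\ldots,d_{j-1}-1\}$. By
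Lemma 2.2, the graph has at most $3^{j-1}Mnd_j$ edges.

It remains to check that $d_i\le\log^{(i)}d+4$ for every $i$. This holds for $i=0$. For every $L\ge1$ we
have $L+4\le4\max(2,L)$, so that $\log_2(L+4)\le\log L+2$. Taking $L=\log^{(i)}d$, we obtain by induction
$$d_{i+1}\le\log_2(L+4)+2\le\log^{(i+1)}d+4.\qquad\Box$$

\section{Proof of Theorem 1---using Theorems 2 and 3}

Let $G$ be a $k$-locally plane topological graph with $n$ vertices, where $k\ge2^{j+1}+2$. We may assume
that $G$ has at least one edge and no isolated vertices. As usual, we can replace the edges by nearby
polygonal arcs in general position without creating a new pair of crossing edges. So we assume that $G$ is
polygonal. Call its vertices, bends, and crossing points {\em special}. After a rotation, no two special
points have the same $x$-coordinate.

For an edge $e$, let $R(e)$ be the largest $x$-coordinate of a point of $e$. It is attained at a bend or at
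an endpoint of $e$. Since a bend belongs to only one edge, the edges with a given value of $R$ form a star.
For a vertex $v$, let $R(v)$ be the maximum of $R(e)$ over the edges $e$ incident to $v$. Let
$$\xi_0<\xi_1<\cdots<\xi_{d-1}$$
be the distinct values of $R(v)$, so that $d\le n$. Define $f(v)=t$ if $R(v)=\xi_t$, and put $s=2^j-2$.

We claim that $f$ is $(s,10)$-thin. Fix $t\in\{0,\ldots,d-1\}$, and let $e=uv$ be an edge whose $s$-span
contains $t$. Then
$$R(e)\le\min(R(u),R(v))\le\xi_t.$$
The edges with $R(e)=\xi_t$ form a star, which is $1$-sparse.

Suppose now that $R(e)<\xi_t$. Let $\lambda$ be the line $x=\xi_t-\varepsilon$, where $\varepsilon>0$ is so
small that no special point has its $x$-coordinate between $\xi_t-\varepsilon$ (inclusive) and $\xi_t$
(exclusive). Then $e$ is free with respect to $\lambda$. The upper end of the $s$-span of $e$ is at least
$t$, so there is a vertex $w$ with $R(w)\ge\xi_t$ at distance at most $s$ from an endpoint $z$ of $e$. Walk
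from $z$ to $w$, and then along an edge at $w$ that has a point with $x$-coordinate $R(w)$. This walk has
length at most $s+1$. It starts to the left of $\lambda$ and visits a point to the right of $\lambda$.
Hence the depth of $z$ is at most $s+1$.

Since
$$2(s+1)+4=2^{j+1}+2\le k,$$
Theorem 2 applies with $r=s+1$. It shows that the edges $e$ under consideration with $R(e)<\xi_t$ form a
$9$-sparse graph. Together with the star, they form a $10$-sparse graph, as claimed.

Theorem 1 now follows from Theorem 3, with $M=10$ and $d\le n$. $\Box$

\section{Free edges of small depth\\
---Proof of Theorem 2}

Suppose that two distinct edges belong to a walk of length at most $k$. Joining them by a shortest path,
we see that they also belong to a path of length at most $k$. Thus, in our graph,
\begin{equation}\label{walk}
\mbox{no two edges of a walk of length at most $2r+4$ cross.}
\end{equation}

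Let $H$ be the graph formed by the free edges that have an endpoint of depth at most $r$. The depths of the
two endpoints of a free edge differ by at most $1$, so every vertex of $H$ has depth at most $r+1$. Let $U$
be a set of $h$ vertices of $H$. We have to show that $U$ spans at most $9h$ edges of $H$.

For every vertex $v$ of depth $1$, choose an edge at $v$ that meets $\lambda$. Its portion from $v$ to the
first point on $\lambda$ is called the {\em stub} of $v$. Different stubs end at different points, because
$\lambda$ contains no vertex, bend, or crossing point. In particular, two stubs that are portions of the
same edge are disjoint.

For every vertex $v$ of finite depth $i\ge2$, choose a free edge from $v$ to a vertex of depth $i-1$. For
example, we can take the first edge of a shortest walk in the definition of depth. Call it the {\em parent
edge} of $v$. Following parent edges and then a stub, we obtain for each vertex $v$ of finite depth $i$ a
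{\em route} $P(v)$ from $v$ to $\lambda$. It consists of $i-1$ free edges and one stub.

Let $F$ be the union of the routes $P(u)$, $u\in U$. As an abstract graph, $F$ is a forest, and each of its
trees is attached to $\lambda$ by a single stub. The drawing of $F$ may have crossings.

If an edge of $H$ spanned by $U$ belongs to $F$, then it is the parent edge of a vertex of $U$. So there are
at most $h$ such edges. The other edges of $H$ spanned by $U$ will be called {\em chords}.

\medskip

\noindent {\bf Definition.} A chord is

of {\em type 1} if both of its endpoints have depth at most $r$,

of {\em type 2} if one endpoint has depth $r$ and the other has depth $r+1$.

\medskip

Every chord is of one of these two types. For $u\in U$, the edges and the stub (if any) of $F$ at $u$ cut a
small disk around $u$ into {\em sectors}, whose number is the degree of $u$ in $F$. Each chord leaves each
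of its endpoints through a sector, and we say that it {\em joins} these two sectors. Since $G$ has no
multiple edges, no two chords join the same pair of sectors.

\medskip

\noindent {\bf Claim 4.1.} {\em There are at most $2h$ sectors.}

\smallskip

\noindent {\bf Proof.}
Every $u\in U$ has exactly one parent edge or stub of its own, and these contribute $h$ to the sum of the
degrees. Any other edge $e$ of $F$ at a vertex $u\in U$ is the parent edge of a neighbour of $u$. Among the
vertices of $U$ whose route contains $e$, assign to $e$ one of smallest depth, say $w$. Then $u$ is the
first vertex of $U$ after $w$ on $P(w)$, and $e$ is the edge along which $P(w)$ arrives at $u$. Thus $w$
determines the pair $(u,e)$, and there are at most $h$ such pairs. $\Box$

\medskip

Next, we order the sectors. Walk upwards along the left side of $\lambda$. Whenever we reach the end of a
stub of $F$, we walk once around its tree, keeping the tree on our right, and then continue along
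$\lambda$. Crossings are ignored during this tour. In other words, the tour is determined by the order of
the stubs along $\lambda$ and by the cyclic order of the edges and stubs around each vertex. It passes
through every sector exactly once. Write $\alpha<\beta$ if it passes through $\alpha$ before $\beta$.

\medskip

\noindent {\bf Claim 4.2.}
{\em There are no four sectors $\alpha'<\alpha<\beta<\beta'$ such that the three pairs
$\alpha'\beta$, $\alpha\beta$, and $\alpha\beta'$ are joined by chords of the same type.}

\smallskip

\noindent {\bf Proof.}
Suppose that there are such sectors, and let $u',u,v,v'$ be the vertices at which
$\alpha',\alpha,\beta,\beta'$ lie, respectively. The three chords form a walk $W=u'vuv'$. Let
$$F'=P(u')\cup P(u)\cup P(v)\cup P(v').$$

First we show that there is no crossing in the drawing of $F'\cup W$. Let $y,z\in\{u',u,v,v'\}$. The routes
$P(y)$ and $P(z)$, with their stubs extended to full edges, and the portion of $W$ between $y$ and $z$
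together form a walk. We estimate its length.

If $y$ and $z$ are joined by at most two edges of $W$, the length is at most $2(r+1)+2=2r+4$. Otherwise,
$y$ and $z$ are the two ends $u'$ and $v'$ of $W$. If the chords are of type 1, the length is at most
$2r+3$. If they are of type 2, the depths alternate between $r$ and $r+1$ along $W$. The depths of $u'$ and
$v'$ then add up to $2r+1$, and the length is $2r+4$.

Any two edges that contribute to $F'\cup W$ belong to one of these walks. Indeed, for two edges in routes
we take the initial vertices of those routes. For two chords we take $u'$ and $v'$. For a chord and an edge
of $P(y)$, we take for $z$ a suitable end of $W$. By (\ref{walk}), no two of these edges cross.

Thus $F'$ consists of pairwise disjoint plane trees, each attached to $\lambda$ at one point. Perform the
tour described above around $F'$ in place of $F$, staying very close to $F'\cup\lambda$. We obtain a simple
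curve $\Gamma$, unbounded in both directions. The region $\Omega$ on its left is homeomorphic to a
half-plane.

The chords $u'v$ and $uv'$ lie to the left of $\lambda$ and meet $F'$ only at their endpoints. So $\Gamma$
crosses each of them exactly twice, once near each end, and the portion between these two points lies in
$\Omega$. The tour around $F'$ arises from the tour around $F$ by omitting some subtrees. Therefore, the
four points occur along $\Gamma$ in the same order as the sectors $\alpha',\alpha,\beta,\beta'$. The chord
$u'v$ connects the first point to the third, and the chord $uv'$ connects the second to the fourth. Two
arcs in a half-plane whose endpoints alternate along the boundary must meet. Hence $u'v$ and $uv'$ cross, a
contradiction. $\Box$

\medskip

\noindent {\bf Claim 4.3.} {\em There are at most $4h$ chords of each type.}

\smallskip

\noindent {\bf Proof.}
Consider only the chords of one type. At every sector, mark at most two of them. Among the chords that join
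it to later sectors, mark the one going to the last such sector. Among those that join it to earlier
sectors, mark the one going to the first such sector. By Claim 4.1, at most $4h$ chords are marked.

Suppose that a chord joining $\alpha<\beta$ is not marked. Then some chord joins $\alpha$ to a sector
$\beta'>\beta$, and some chord joins $\beta$ to a sector $\alpha'<\alpha$. This contradicts Claim 4.2, so
every chord is marked. $\Box$

\medskip

Altogether, $U$ spans at most $h$ edges of $H$ that belong to $F$, and at most $4h$ chords of each of the
two types. The total is at most $9h$, and Theorem 2 follows. $\Box$

\end{document}
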